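\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathsf m}
\newcommand{\kk}{\mathsf k}
\newcommand{\Q}{\mathsf Q}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{\textbf{Unbounded nodal hypersurfaces for all ergodic isotropic smooth Gaussian fields in dimension $d\ge3$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

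\begin{document}
\maketitle

\begin{abstract}
We prove Sarnak's conjecture that the monochromatic random wave in $\R^d$, $d\ge3$, has a strictly positive critical level and an unbounded nodal component. The same holds for every non-trivial centered, stationary, isotropic and ergodic $C^3$ Gaussian field, with no condition on the sign of the correlations or on their rate of decay. The unbounded component exists in slabs of any positive thickness. If the correlations decay polynomially, with any exponent, one component meets all balls of polylogarithmic radius. The proof couples two copies of the field so that their sum is uniformly positive on a random surface.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $f$ be a smooth centered stationary Gaussian field on $\R^d$, with covariance $\kappa(x)=\E[f(0)f(x)]$. Its critical level is
\[
\ell_c:=\sup\{\ell\in\R:\ \{f\ge\ell\}\text{ has an unbounded component a.s.}\}.
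\]
In the plane, Muirhead, Rivera and Vanneuville \cite{MRV} showed that $\ell_c=0$ for non-degenerate isotropic fields with $\kappa(x)=O((\log\log|x|)^{-2-\eps})$. For $d\ge3$ one expects $\ell_c>0$. Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} proved this for the Bargmann--Fock field and for a class of positively correlated fields with fast decay of correlations. Here we prove it for all ergodic isotropic smooth fields. We begin with the example that motivated the question.

\subsection{The monochromatic random wave in dimension $d\ge3$}

The monochromatic random wave is the field whose spectral measure is the uniform probability measure on the unit sphere of $\R^d$. Its covariance changes sign and decays only like $|x|^{-(d-1)/2}$. Throughout, $\R^{d'}$ is identified with $\R^{d'}\times\{0\}^{d-d'}$.

\begin{theorem}\label{thm:wave}
Let $f$ be the monochromatic random wave in $\R^d$, $d\ge3$. Then $\ell_c>0$, and a.s.\ $\{f=\ell\}\cap\R^3$ has an unbounded component for all $\ell$ in a deterministic neighbourhood of $0$.
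\end{theorem}

This was conjectured by Sarnak, see \cite[Conjecture 1.10]{DRRV}. Rivera \cite{Riv} proved it for $d$ sufficiently large, by comparison with the Bargmann--Fock field.

\subsection{Extension to all ergodic isotropic fields}

\begin{ass}\label{ass}
The Gaussian field $f$ is centered, stationary, isotropic and a.s.\ $C^3$. Moreover $\kappa(0)>0$, and $\kappa(x)\to0$ as $|x|\to\infty$.
\end{ass}

For isotropic fields, $\kappa\to0$ is equivalent to ergodicity. It only rules out an independent random constant as a summand of $f$.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $f$ satisfy Assumption \ref{ass}.
\begin{itemize}
\item[i)] There exists $c>0$ such that, for every $L\in(0,1]$, a.s.\ the following holds for all $|\ell|\le cL$. Each of the sets $\{f>\ell\}$, $\{f<\ell\}$ and $\{f=\ell\}$, intersected with $\R^2\times[0,L]$, has an unbounded component. In particular $\ell_c>0$.
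\item[ii)] Suppose also that $\kappa(x)=O(|x|^{-\beta})$ for some $\beta>0$. There exist $\ell_*,N>0$ such that a.s., for all $|\ell|\le\ell_*$ and $3\le d'\le d$, some component of $\{f=\ell\}\cap\R^{d'}$ meets every ball of radius $(\log R)^N$ contained in $[-R,R]^{d'}$, for all large $R$.
\end{itemize}
\end{theorem}

Both items apply to the monochromatic random wave, so Theorem \ref{thm:wave} follows. The closest earlier result is \cite[Theorem 1.7]{DRRV}. It gives ii), and an unbounded component in a sufficiently thick slab, when $f$ is the convolution of white noise with a smooth radial kernel $q\ge0$ that decays like $|x|^{-\beta}$ for a sufficiently large $\beta$. Theorem \ref{thm:main} contains that result.

We do not prove that the unbounded component is unique. Severo \cite{Sev} proved uniqueness when the spectral density is bounded below near the origin, which excludes the monochromatic wave. Nor do we prove that the linear dependence on $L$ in i) is optimal.

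\subsection{Strategy of the proof}

\textbf{A surface on which the self-dual level is positive.} On a plane, duality and the symmetry $f\mapsto-f$ show that squares are crossed with probability $1/2$ at level $0$. We construct a random graph $\Sigma$ close to the plane, and two copies $f,f^*$ of the field, such that $(f,\Sigma)$ and $(f^*,\Sigma)$ have the same law and
\[
f+f^*\ge2\delta>0\quad\text{everywhere on }\Sigma .
\]
The duality argument, applied on $\Sigma$, then works at level $\delta$.

Near the plane, $(f+f^*)(x,s)$ is roughly $a(x)+s\,b(x)$. We arrange that $a$ is positive on a network with bounded faces and that $b$ has a constant sign in each face. The surface is obtained by pushing each face up or down according to that sign. Deformed planes also appear in \cite{DRRV}, where they are deterministic and serve another purpose. A symmetry that yields a positive level appears, in a different form, in the work \cite{DPR} on the Gaussian free field.

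\medskip
\textbf{Planar percolation on the surface.} The restriction of $f$ to $\Sigma$ is not Gaussian, and no FKG inequality is available for it. Following \cite{MRV}, we use hypercontractivity and sprinkling instead. We prove a variance bound in the style of Talagrand \cite{Tal} and Chatterjee \cite{Cha}, and deduce from it a sprinkled FKG inequality. The cascading argument of K\"ohler-Schindler and Tassion \cite{KT} then gives box-crossing estimates at all scales.

\medskip
\textbf{Renormalization without a rate.} At scale $R$ we remove the frequencies below $1/R$. These are almost constant on a box of size $R$, and their sum tends to $0$ a.s. The remaining errors are summable over the scales, however slowly $\kappa$ decays.

\medskip
\textbf{Organization of the paper.} Section \ref{s2} collects preliminaries, and the surface is built in Section \ref{s3}. Sections \ref{s4}--\ref{s6} develop the planar theory. Items i) and ii) are proved in Sections \ref{s7} and \ref{s8}.

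\section{Notations and preliminary properties}\label{s2}

The restriction of $f$ to $\R^3$ satisfies Assumption \ref{ass}, so until Section \ref{s8} we take $d=3$. Points are written $X=(x,s)\in\R^2\times\R$. Let $B_R=[-R,R]^2$, and let $\Gamma$ be the group of isometries of $\R^2$ that preserve $\Z^2$. Set
\[
\bar\kappa(r)=\sup_{|X|\ge r}|\kappa(X)|,\qquad w(x)=(1+|x|)^{-3},\qquad w_k=w(\cdot-k)\quad(k\in\Z^2).
\]
We use freely that $\sum_kw_k\le C$, $w\star w\le Cw$ and $\sum_kw_k(x)w_k(y)\le Cw(x-y)$. The constants $c,C>0$ may depend on the law of $f$ and change from line to line.

\subsection{The spectral measure}

The spectral measure $\mu$ is a mixture of uniform measures on spheres. The mixing measure $\m$ is a non-zero finite measure on $(0,\infty)$, and $\int\lambda^6\m(d\lambda)<\infty$ because $f$ is $C^3$. Write a frequency of modulus $\lambda$ as $\zeta=(\xi,\pm\omega)$, with $\xi\in\R^2$ and $\omega=\sqrt{\lambda^2-|\xi|^2}$. Then
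\begin{equation}\label{spec}
\kappa(X)=\int\frac{\sin(\lambda|X|)}{\lambda|X|}\,\m(d\lambda),\qquad
\mu(d\zeta)=\sum_\pm\mathbf 1_{|\xi|<\lambda}\frac{d\xi\,\m(d\lambda)}{4\pi\lambda\omega}.
\end{equation}
The Cameron--Martin space $\mathcal H$ consists of the real functions $h(X)=\int e^{i\zeta\cdot X}g(\zeta)\mu(d\zeta)$, with $\|h\|_{\mathcal H}=\|g\|_{L^2(\mu)}$.

\begin{lemma}\label{trace}
For $h\in\mathcal H$ and $s\in\R$, the Sobolev norm of $\partial_sh(\cdot,s)$ satisfies $\|\partial_sh(\cdot,s)\|_{H^2(\R^2)}\le C\|h\|_{\mathcal H}$.
\end{lemma}
\begin{proof}
Let $u$ be the planar Fourier transform of $\partial_sh(\cdot,s)$. By \eqref{spec} and the Cauchy--Schwarz inequality,
\[
(1+|\xi|^2)^2|u(\xi)|^2\le C\int_{\lambda>|\xi|}(1+\lambda^2)^2\omega^2\,\frac{\m(d\lambda)}{\lambda\omega}\;\cdot\;\sum_\pm\int_{\lambda>|\xi|}|g(\xi,\pm\omega)|^2\,\frac{\m(d\lambda)}{\lambda\omega}.
\]
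The first integral is bounded because $\omega\le\lambda$. Now integrate over $\xi$.
\end{proof}

\subsection{Classical tools}

\begin{itemize}
\item \emph{Duality.} If $u$ is continuous on a rectangle and $\ell'<\ell$, then $\{u>\ell'\}$ contains a left-right crossing or $\{u<\ell\}$ contains a top-bottom crossing.
\item \emph{Hypercontractivity} \cite{OD}. Consider countably many independent standard Gaussians and uniform signs. Let $P$ be the Markov operator that multiplies the Hermite--Walsh component of total degree $n$ by $2^{-n/2}$. Then $\|PY\|_2\le\|Y\|_{3/2}$.
\item \emph{Covariance and concentration} \cite{Cha}. Let $Y,Y'$ be Lipschitz functions of a standard Gaussian sequence $G$, and let $G^u$ be a copy of $G$ with correlation $u$. Then $\Cov(Y,Y')=\int_0^1\E\langle\nabla Y(G),\nabla Y'(G^u)\rangle\,du$. If $Y$ is $1$-Lipschitz, then $\Pro[Y\ge\E Y+r]\le e^{-r^2/2}$.
\item \emph{Contraction} \cite{Caf}. If $W''\ge1$, the increasing map that sends the standard Gaussian law to the probability measure $e^{-W(u)}du$ is $1$-Lipschitz.
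\end{itemize}

\section{A surface on which the self-dual level is positive}\label{s3}

\subsection{Setting}

In this section we dilate space by a factor that depends only on the law of $f$. This only affects the constants in Theorem \ref{thm:main}.

\begin{proposition}\label{surface}
After this dilation, there exist $\eta,t_0\in(0,1)$ such that the following holds for $t\in(0,t_0]$. One can realize $f$ as a function of independent uniform signs $\sigma$ and independent standard Gaussians $G$, and find a continuous $\chi:\R^2\to[-1,1]$ depending only on $\sigma$, such that the field
\[
F(x)=F(x;\sigma,G):=f(x,t\chi(x))
\]
is $\Gamma$-invariant in law and satisfies
\begin{equation}\label{gain}
F(\cdot\,;\sigma,G)+F(\cdot\,;\sigma,-G)\ge2\delta\quad\text{on }\R^2,\qquad\text{where }\delta:=\eta t/10.
\end{equation}
\end{proposition}

\begin{corollary}\label{square}
For $\ell<\delta$ and $n\in\N$, the set $\{F>\ell\}$ contains a left-right crossing of $B_n$ with probability at least $1/2$.
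\end{corollary}
\begin{proof}
If it does not, then $\{F<\delta\}$ contains a top-bottom crossing. By \eqref{gain}, $F(\cdot\,;\sigma,-G)>\ell$ on that crossing. Since $F(\cdot\,;\sigma,-G)$ has the law of $F$, the result follows by rotation invariance.
\end{proof}

The proof of Proposition \ref{surface} rests on two lemmas. The first one couples two Gaussian variables so that their sum is bounded and stays away from $0$.

\begin{lemma}\label{onevar}
There are smooth increasing $1$-Lipschitz functions $\Lambda_\pm:\R\to\R$ such that
\[
|\Lambda_\pm(u)-u|\le2,\qquad\pm\big(\Lambda_\pm(u)+\Lambda_\pm(-u)\big)\in[1,2],
\]
and $\Lambda_\sigma(G)$ is standard Gaussian when $G$ is standard Gaussian and $\sigma$ is an independent uniform sign.
\end{lemma}
\begin{proof}
Let $\nu_\pm$ have density $1\pm\tanh u$ with respect to the standard Gaussian law, and let $\Lambda_\pm$ be the increasing map sending the Gaussian law to $\nu_\pm$. The last claim is then clear, and $\Lambda_-(u)=-\Lambda_+(-u)$.

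The Lebesgue density of $\nu_\pm$ is $e^{\pm u-V(u)}$, with $V(u)=u^2/2+\log\cosh u+\text{const}$. Since $1\le V''\le2$, the maps $\Lambda_\pm$ are $1$-Lipschitz.

A monotone likelihood ratio implies stochastic order, and hence an order between the quantile maps. This gives $\Lambda_-\le\mathrm{id}\le\Lambda_+$. Next, the ratio of the density of $\nu_+$ at $u$ to that of $\nu_-$ at $u-r$ has logarithmic derivative $2-V'(u)+V'(u-r)$. This is non-negative for $r=1$ and non-positive for $r=2$. Hence $1\le\Lambda_+-\Lambda_-\le2$, and the remaining claims follow.
\end{proof}

\subsection{A random pattern in the plane}

Fix a Lipschitz function $\theta:[0,\infty)\to[-1,1]$ with $\theta(0.3)=1$, $\theta(0.4)=-1$ and $\theta=0$ on $[0.45,\infty)$. Let $\theta_z(x)=\theta(|x-z|_\infty)$. Let $C_z^+$ and $C_z^-$ be the square loops $|x-z|_\infty=0.3$ and $|x-z|_\infty=0.4$, so that $\pm\theta_z=1$ on $C_z^\pm$. Choose $A_1$ such that $\sum_{z\in\Z^2}c_z\theta_z$ is $A_1$-Lipschitz whenever $|c_z|\le2$.

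We declare certain functions \emph{active}, in three rounds. Let $I_j$ be the set of functions that are active in round $j$ for at least one outcome of the earlier rounds. Each $v\in I_j$ carries its own independent uniform sign $\sigma_v$.
\begin{enumerate}
\item The functions $v=\theta_z$, $z\in\Z^2$, are active. Let $\mathcal N_1$ be the union of the loops $C_z^{\sigma_v}$.
\item The functions $v=A_1\theta_z\dist(\cdot,\mathcal N_1)$, $z\in\Z^2+(\frac12,\frac12)$, are active. Let $\mathcal N$ be the union of $\mathcal N_1$ and the corresponding loops $C_z^{\sigma_v}$.
\item For each component $H$ of $\R^2\setminus\mathcal N$, the function $v=\mathbf 1_H\dist(\cdot,\partial H)$ is active. Let $\chi=\sum\sigma_vv$, the sum being over these functions.
\end{enumerate}

Every component $H$ has diameter less than $2$. Indeed, either $H$ lies inside a selected loop, or it avoids the closed squares of side $1/2$ centered at the points of $\Z^2\cup(\Z^2+(\frac12,\frac12))$. These are the black squares of a checkerboard, so in the second case $H$ lies in one white square. In particular $|\chi|=\dist(\cdot,\mathcal N)\le1$.

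The construction is therefore local. The elements of $I_1\cup I_2\cup I_3$ are uniformly bounded and uniformly Lipschitz, their supports have bounded diameter, and boundedly many supports meet a given unit square. Whether $v$ is active depends only on signs from earlier rounds within a bounded distance. All the rules commute with $\Gamma$.

\begin{lemma}\label{pattern}
There is an absolute constant $A$ with the following property. For any signs and any coefficients $c_v\in[1,2]$, the functions
\[
a=\sum_{v\in I_1\cup I_2\text{ active}}c_v\sigma_vv,\qquad b=\sum_{v\in I_3\text{ active}}c_v\sigma_vv
\]
satisfy $a+A\chi b\ge1/2$ on $\R^2$.
\end{lemma}
\begin{proof}
The contribution of round 1 to $a$ is at least $1$ on $\mathcal N_1$, so it is at least $1-A_1\dist(\cdot,\mathcal N_1)$ everywhere. The contribution of round 2 vanishes on $\mathcal N_1$, and is at least $A_1\dist(\cdot,\mathcal N_1)$ on the loops selected in round 2. Hence $a\ge1$ on $\mathcal N$.

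Let $D=\dist(\cdot,\mathcal N)$. The function $a$ is $A_2$-Lipschitz for an absolute constant $A_2$, so $a\ge1-A_2D$. Also $\chi b\ge D^2$. Take $A=A_2^2/2$.
\end{proof}

\subsection{Proof of Proposition \ref{surface}}

\textbf{Smoothing and extension.} Choose a radial Schwartz function $\rho\ge0$ on $\R^2$ with $\int\rho=1$ and with $\hat\rho$ supported in a disc $\{|\xi|\le\lambda_0\}$, $\lambda_0\ge1$. By scaling we can make $\int|y|\rho(y)dy$ as small as we like. The functions $a,b$ are uniformly Lipschitz, so we may assume that they always satisfy
\begin{equation}\label{smooth}
\rho\star a+A\chi\,(\rho\star b)\ge1/4 .
\end{equation}
Now dilate space so that $\m([2\lambda_0,4\lambda_0])>0$, and let $\m_0$ be the normalized restriction of $\m$ to this interval. For $v:\R^2\to\R$ and $j=0,1$, set $E_jv(\cdot,s)=K_j(\cdot,s)\star v$, where
\[
\hat K_0(\xi,s)=\hat\rho(\xi)\int\cos(s\omega)\,\m_0(d\lambda),\qquad
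\hat K_1(\xi,s)=\hat\rho(\xi)\int\frac{\sin(s\omega)}{\omega}\,\m_0(d\lambda).
\]
These multipliers are smooth and compactly supported in $\xi$. Hence, for $|s|\le1$,
\begin{equation}\label{kern}
|K_0-\rho|\le Cs^2w,\qquad|K_1-s\rho|\le C|s|^3w,\qquad|K_j|+|\partial_sK_j|\le Cw.
\end{equation}
By \eqref{spec}, $E_jv$ is represented in $\mathcal H$ by a function $g$ supported in $\{2\lambda_0\le\lambda\le4\lambda_0\}$ with $|g|\le C|\hat\rho\hat v|$. Therefore $\|E_jv\|_{\mathcal H}\le C\|v\|_{L^2}$.

\medskip
\textbf{Coordinates.} Let $I=\Z^2\sqcup I_1\sqcup I_2\sqcup I_3$. The indices in $\Z^2$ are auxiliary: they carry no sign and are never active. Define
\[
e_k=\eta E_0w_k\ \ (k\in\Z^2),\qquad e_v=\eta tE_0v\ \ (v\in I_1\cup I_2),\qquad e_v=\eta AE_1v\ \ (v\in I_3).
\]
Give each $i\in I$ a base point $k(i)\in\Z^2$, with $k(k)=k$ and $k(v)$ within a bounded distance of the support of $v$. Each point is the base point of boundedly many indices. By \eqref{kern}, $|e_i|+|\partial_se_i|\le Cw_{k(i)}$ on $\R^2\times[-1,1]$.

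We have $\|\sum_ic_ie_i\|_{\mathcal H}\le C\eta|c|_{\ell^2}$ uniformly in $t\le1$, and $cw\le\rho\star w\le Cw$. So we can fix $\eta$, and then $t_0$, such that for $t\le t_0$
\begin{equation}\label{bessel}
\Big\|\sum_{i\in I}c_ie_i\Big\|_{\mathcal H}\le|c|_{\ell^2},\qquad cw_k\le e_k\le w_k\ \text{ on }\R^2\times[-t,t].
\end{equation}

Let $g_0$ be a Gaussian field whose spectral measure is the restriction of $\mu$ to $\{\lambda\le1\}$, and let $\kappa_0$ be its covariance. By \eqref{bessel}, $c\mapsto\sum c_ie_i$ is a contraction into the Cameron--Martin space of $\kappa-\kappa_0$. Its adjoint is then a contraction too, which means that $\kappa-\kappa_0-\sum_{i\in I}e_i\otimes e_i$ is a covariance kernel. Let $\varphi$ be the sum of $g_0$ and an independent centered Gaussian field with this kernel. Expand it as $\varphi=\sum_{j\in\N}G_je_j$, with deterministic $e_j$ and independent standard Gaussians $G_j$. Add independent standard Gaussians $(G_i)_{i\in I}$, and let $G=(G_j)_{j\in I\sqcup\N}$. Then
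\[
f^0:=\varphi+\sum_{i\in I}G_ie_i
\]
is a copy of the field that does not depend on $\sigma$.

\medskip
\textbf{The field.} Let $Z_i=\Lambda_{\sigma_i}(G_i)$ if $i$ is active, and $Z_i=G_i$ otherwise. Set
\[
f:=\varphi+\sum_{i\in I}Z_ie_i .
\]
Condition on the signs and Gaussians of the rounds before round $j$. This determines which indices of $I_j$ are active. By Lemma \ref{onevar}, the variables $(Z_i)_{i\in I_j}$ are then independent standard Gaussians. So the whole family $(Z_i)_{i\in I}$ is i.i.d.\ standard Gaussian and independent of $\varphi$, and $f$ has the right law. The construction commutes with $\Gamma$, so $(f,\chi,(G_k)_{k\in\Z^2})$ is $\Gamma$-invariant in law.

When we add the fields associated with $G$ and $-G$, everything cancels except the active terms. By Lemma \ref{onevar}, these add up to $\sum c_v\sigma_ve_v$ with $c_v\in[1,2]$. By \eqref{kern} and \eqref{smooth}, the left-hand side of \eqref{gain} at $x$ is therefore
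\[
\eta t\,\big(E_0a+At^{-1}E_1b\big)(x,t\chi(x))\ \ge\ \eta t\,(1/4-Ct^2).
\]
This is at least $\eta t/5$ once $t_0$ is small enough. \qed

\subsection{Dependence on the coordinates}

From now on $t$ is fixed, and constants may depend on it. We write $\nabla$ for the gradient with respect to $G$. For $b\in\ell^2(I\sqcup\N)$ let $h_b=\sum_jb_je_j$. Then $\|h_b\|_{\mathcal H}\le|b|$, because $\sum_je_j\otimes e_j=\kappa$, and $h_G=f^0$. Fix a large constant $r_0$ and define the quadratic forms
\[
\Q_k(b)=b_k^2+\int_{-1}^1\|\partial_sh_b(\cdot,s)\|^2_{H^2(k+B_{r_0})}\,ds,\qquad k\in\Z^2 .
\]
The number $Q:=\E\Q_k(G)$ is finite and independent of $k$. By Lemma \ref{trace},
\begin{equation}\label{sumQ}
\sum_k\Q_k(b)\le C|b|^2 .
\end{equation}

\begin{lemma}\label{dep}
Let $\kk(r)=\bar\kappa(r)+C(1+r)^{-3}$, with $C$ large enough.
\begin{itemize}
\item[a)] Adding $u$ to $G_k$, $k\in\Z^2$, adds $uq_k$ to $F$, where $q_k$ depends only on $\sigma$ and $cw_k\le q_k\le w_k$.
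\item[b)] For any two configurations, $|\langle\nabla F(x;\sigma,G),\nabla F(y;\sigma',G')\rangle|\le\kk(|x-y|)$.
\item[c)] Flipping $\sigma_i$ changes $F$ by at most $C(1+\Q_k(G)^{1/2})\,w_k$, where $k=k(i)$.
\item[d)] For $r\ge C$, changing any set of signs based at distance at least $r$ from $x$ changes $F(x)$ by at most $C/r$.
\end{itemize}
\end{lemma}
\begin{proof}
Item a) is \eqref{bessel}, with $q_k(x)=e_k(x,t\chi(x))$.

For b), let $X,X'$ be the two points of the two surfaces. Since $0\le\Lambda_\pm'\le1$, the scalar product is at most $|\kappa(X-X')|+2\sum_{i\in I}|e_i(X)e_i(X')|$ in absolute value.

For c) and d), recall that $|Z_j-G_j|\le2$. Flipping $\sigma_i$ changes boundedly many $Z_j$, all based near $k$, so it changes $f$ by at most $Cw_k$ on $\R^2\times[-1,1]$. It changes $\chi$ only on $k+B_{r_0}$. There, moving the surface changes $F(x)$ by at most
\[
\int_{-1}^1|\partial_sf(x,s)|\,ds\le C+\int_{-1}^1|\partial_sf^0(x,s)|\,ds\le C+C\Q_k(G)^{1/2},
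\]
by the planar Sobolev embedding. This proves c). In d), $\chi(x)$ is unchanged and $f(x,\cdot)$ changes by at most $C\sum_{|k-x|\ge r-C}w_k(x)\le C/r$.
\end{proof}

\section{A sprinkled FKG inequality}\label{s4}

\subsection{Small influences imply small variance}

Call $\Phi:C(\R^2)\to[0,1]$ \emph{admissible} if it is non-decreasing and $|\Phi(u)-\Phi(u')|\le\sup_D|u-u'|$ for some compact set $D$. Define
\[
\Inf_k(\Phi)=\E[G_k\Phi(F)],\qquad k\in\Z^2 .
\]

\begin{proposition}\label{var}
For every $\eps>0$ there exists $\tau>0$ such that $\Var\Phi(F)\le\eps$ for every admissible $\Phi$ with $\sup_k\Inf_k(\Phi)\le\tau$.
\end{proposition}

The Gaussian part of the proof follows \cite{Cha,MRV}. The new difficulty comes from the signs: flipping one of them moves the surface, and the effect on $F$ is unbounded.

\begin{proof}
Replace $u$ by its piecewise linear interpolation on a fine mesh, and mollify the resulting function of finitely many variables. This approximates $\Phi(F)$ in $L^2$, and hence approximates the influences uniformly in $k$. So we may assume that
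\[
Y:=\Phi(F)=\phi(F(x_1),\dots,F(x_p))
\]
with $\phi$ smooth, $\partial_j\phi\ge0$ and $\sum_j\partial_j\phi\le1$. The random measure $\nu=\sum_j\partial_j\phi(F(x_1),\dots,F(x_p))\,\delta_{x_j}$ has mass at most $1$, and $\nabla Y=\int\nabla F(x)\,\nu(dx)$. By Gaussian integration by parts, $\Inf_k=\E\,\partial_{G_k}Y=\E\int q_k\,d\nu$. Writing $\nu_k=\nu(k+[0,1)^2)$, we get
\begin{equation}\label{inf}
\E\nu_k\le C\Inf_k,\qquad\sum_k\Inf_k\le C,\qquad\sum_k\Inf_k^{4/3}\le C\tau^{1/3}.
\end{equation}

Let $D_iY$ be half the difference between the values of $Y$ at $\sigma_i=1$ and at $\sigma_i=-1$. Let $Y_n$ be the component of $Y$ of total degree $n$. Then
\begin{align*}
\mathcal E&:=\E|\nabla Y|^2+\sum_i\|D_iY\|_2^2=\sum_nn\|Y_n\|_2^2,\\
\mathcal E'&:=\E|P\nabla Y|^2+\sum_i\|PD_iY\|_2^2=\sum_nn2^{1-n}\|Y_n\|_2^2 .
\end{align*}
Hence $\Var Y\le\mathcal E/n+2^n\mathcal E'$ for every $n\ge1$. It suffices to show that $\mathcal E\le C$, and that $\mathcal E'\to0$ as $\tau\to0$, uniformly in $\Phi$.

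\medskip
\textbf{Step 1: the Gaussian variables.} By Lemma \ref{dep} b), $|\nabla Y|^2\le\kk(0)$. Since $P$ is a Markov operator, the same item gives, for $r\ge1$,
\[
|P\nabla Y|^2\le\iint\kk(|x-y|)\,P\nu(dx)\,P\nu(dy)\le\kk(r)+Cr^2\sum_k(P\nu_k)^2 .
\]
By hypercontractivity, $\E(P\nu_k)^2\le\|\nu_k\|_{3/2}^2\le(\E\nu_k)^{4/3}$. With \eqref{inf}, this yields
\begin{equation}\label{step1}
\E|P\nabla Y|^2\le\kk(r)+Cr^2\tau^{1/3}.
\end{equation}

\textbf{Step 2: the signs, where the field is moderate.} Let $k=k(i)$ and $K\ge1$. On the event $\{\Q_k(G)\le K\}$ we have $|G_k|\le\sqrt K$. By Lemma \ref{dep} a) and c), flipping $\sigma_i$ then changes $F$ by at most $Mq_k$, for some $M=M(K)$. So, on this event, monotonicity gives
\[
|D_iY|\le\Phi(F+Mq_k)-\Phi(F-Mq_k)=\int_{-M}^M(\partial_{G_k}Y)\big|_{G_k\to G_k+u}\,du .
\]
For $|u|\le M$, the Gaussian densities at $z$ and $z+u$ are comparable on $\{|z|\le\sqrt K\}$. Therefore
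\begin{equation}\label{step2}
\E\big[|D_iY|\mathbf 1_{\Q_k(G)\le K}\big]\le C_K\Inf_k .
\end{equation}

\textbf{Step 3: the signs, where the field is large.} Let $\Psi=D_iY$, and let $Z=\langle G,b\rangle$ with $|b|=1$. Integration by parts gives $\E[Z^2\Psi^2]=\E\Psi^2+2\E[Z\Psi\langle\nabla\Psi,b\rangle]$. Hence
\[
\E[Z^2\Psi^2]\le2\E\Psi^2+4\E\langle\nabla\Psi,b\rangle^2 .
\]
The form $\Q_k$ is an integral of squares of linear forms, and $\E\Q_k(\nabla\Psi)\le\E\Q_k(\nabla Y)$ by convexity. So
\[
\E[\Q_k(G)\Psi^2]\le2Q\,\E\Psi^2+4\E\Q_k(\nabla Y).
\]
It follows that $\E[\Psi^2\mathbf 1_{\Q_k(G)>4Q}]\le\frac12\E\Psi^2+C\E\Q_k(\nabla Y)$. Combining this with \eqref{step2} for $K=4Q$, and using $|\Psi|\le1$, we obtain
\[
\|D_iY\|_2^2\le C\Inf_k+C\E\Q_k(\nabla Y).
\]
Summing over $i$ with \eqref{inf} and \eqref{sumQ} gives $\sum_i\|D_iY\|_2^2\le C$. Thus $\mathcal E\le C$.

Finally, for any $K\ge1$, hypercontractivity, \eqref{step2} and H\"older's inequality give
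\[
\|PD_iY\|_2^2\le\|D_iY\|_{3/2}^2\le2(C_K\Inf_k)^{4/3}+2\|D_iY\|_2^2\;\Pro[\Q_k(G)>K]^{1/3}.
\]
Together with \eqref{step1}, this shows that $\mathcal E'\le\kk(r)+CK^{-1/3}+C_{r,K}\,\tau^{1/3}$. Choose $r$ and $K$ large, and then $\tau$ small.
\end{proof}

\subsection{Consequences for connection events}

A \emph{connection event} is specified by a non-empty family $\mathcal P$ of paths contained in some compact set. It \emph{occurs at level $\ell$} if $F>\ell$ on some path of $\mathcal P$.

\begin{corollary}\label{fkg}
Let $p,\eps\in(0,1)$.
\begin{itemize}
\item[a)] For every $n$ there exists $c=c(n,p,\eps)>0$ with the following property. If $n$ connection events each have probability at least $p$ at level $\ell$, then they all occur at level $\ell-\eps$ with probability at least $c$.
\item[b)] Suppose that a connection event has probability at least $p$ at level $\ell$, and let $S\subset\Z^2$ be finite. The probability that one of its translates by $S$ occurs at level $\ell-\eps$ tends to $1$ as $|S|\to\infty$, uniformly in the event.
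\end{itemize}
\end{corollary}

The proof of a) is in the spirit of the boosters of \cite{Fri}.

\begin{proof}
To a connection event, associate the admissible functional
\[
\Phi(u)=\min\Big\{\eps,\ \Big(\sup_{\gamma\in\mathcal P}\min_\gamma u-\ell+\eps\Big)_+\Big\}.
\]
Then $\E\Phi(F)\ge p\eps$, and $\Phi(F)>0$ if and only if the event occurs at level $\ell-\eps$.

a) Let $\tau\le1$ be given by Proposition \ref{var} for the variance $(p\eps)^2/2n$. Let $h$ be a deterministic continuous function, and suppose that $\Inf_k(\Phi(\cdot+h))>\tau$ for some $k$. Take $u=\tau/2$. By Lemma \ref{dep} a), and since $\E|e^{uG_k-u^2/2}-1-uG_k|\le u^2$,
\[
\E\Phi(F+h+w_k)\ge\E\Phi(F+h+uq_k)=\E\big[\Phi(F+h)e^{uG_k-u^2/2}\big]\ge\E\Phi(F+h)+\tau^2/4 .
\]
Start from $h=0$ and add such functions $w_k$ for as long as possible. The process stops after at most $4/\tau^2$ steps. At that point, Proposition \ref{var} and Chebyshev's inequality give $\Pro[\Phi(F+h)=0]\le1/2n$.

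Add up the $n$ functions $h$ obtained for the $n$ events. Their sum is at most $\sum_ka_kq_k$, for deterministic $a_k\ge0$ with $\sum a_k\le Cn/\tau^2$. So $F+\sum a_kq_k$ satisfies all the events at level $\ell-\eps$ with probability at least $1/2$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, $F$ does so with probability at least $\frac14\exp(-\sum a_k^2)$.

b) Let $\bar\Phi$ be the average of the translates of $\Phi$ by $S$. It is admissible and $\E\bar\Phi(F)\ge p\eps$. Bessel's inequality gives $\sum_k\Inf_k(\Phi)^2\le1$, so $\Inf_k(\bar\Phi)\le|S|^{-1/2}$ by stationarity. By Proposition \ref{var} and Chebyshev's inequality, $\Pro[\bar\Phi(F)=0]\to0$.
\end{proof}

\section{A box-crossing property at all scales}\label{s5}

\begin{proposition}\label{rsw}
For all $\ell<\delta$ and $\alpha\ge1$, the probability that $\{F>\ell\}$ contains a left-right crossing of $[0,\alpha n]\times[0,n]$ tends to $1$ as $n\to\infty$.
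\end{proposition}

The proof adapts the cascading argument of \cite{KT}. What matters for us is that the cascade always returns to the same level, so the sprinkling does not accumulate over the scales.

We use the standard gluing construction in the following form. Suppose that a rectangle with corners in $\Z^2$ and aspect ratio at least $6/5$ is crossed lengthwise with probability bounded below. Apply Corollary \ref{fkg} a) once, to boundedly many images of this event under $\Gamma$. After lowering the level by $\eps$, we get lower bounds for crossings of longer rectangles of the same width, and for circuits made of such crossings.

\begin{proof}
Fix $\ell_0\in(\ell,\delta)$ and $\eps\in(0,1)$ with $\ell_0-6\eps\ge\ell$. We first work with scales $n\in\{4,16,64,\dots\}$. Let
\[
\mathcal R_n=[-\tfrac32n,\tfrac32n]\times[-n,n],\qquad J_n=[-\tfrac n4,\tfrac n4]\times\{-n\}.
\]
For integers $m\ge1$ and $|y|\le n$, consider the following connection events.
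\begin{itemize}
\item $\mathsf E_n$: a path in $\mathcal R_n$ joins $J_n$ to the left side.
\item $\mathsf W_n(y,m)$: a path in $\mathcal R_n$ joins the left side to $(0,y)+B_m$.
\item $\mathsf A_n(y,m)$: a path in $[-8n,8n]\times[-n,n]$ joins $J_n$ to the top side and avoids $(0,y)+B_m$.
\end{itemize}
Let $c_*=c(3,\frac1{64},\eps)$ be the constant of Corollary \ref{fkg} a). Call $n$ \emph{good} if $\mathsf E_n$ has probability at least $c_*/2$ at level $\ell_0-\eps$. Say that $n$ \emph{reaches} $m$ if, for some $y$, the event $\mathsf W_n(y,m)$ has probability at least $1/64$ at level $\ell_0$.

\medskip
\textbf{Step 1: good scales give long crossings.} Translate $\mathsf E_n$ by $(n/4,0)$. This gives a path in the strip $\R\times[-n,n]$ from $[0,n/2]\times\{-n\}$ to the line $x_1=-5n/4$. The mirror image of this event gives a path from $[-n/2,0]\times\{-n\}$ to the line $x_1=5n/4$. Either one of these paths crosses $[-\frac54n,\frac54n]\times[-n,n]$ by itself, or they intersect inside this rectangle because their endpoints are interlaced. So if $n$ is good, this rectangle is crossed lengthwise at level $\ell_0-2\eps$ with probability at least $c$.

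\medskip
\textbf{Step 2: if $n$ reaches $m$ and is not good, then $4n$ reaches $m$.} Let $y$ be as in the definition. Suppose that $\mathsf W_n(y,m)$, its mirror image and $\mathsf A_n(y,m)$ all occur. The first two paths, together with the box $(0,y)+B_m$, join the vertical sides of $\mathcal R_n$. The third path avoids the box, so it either reaches a vertical side of $\mathcal R_n$ or meets one of the first two paths. In both cases $\mathsf E_n$ or its mirror image occurs. Since $n$ is not good, Corollary \ref{fkg} a) forces
\begin{equation}\label{avoid}
\Pro[\mathsf A_n(y,m)\text{ at level }\ell_0]<1/64 .
\end{equation}

By Corollary \ref{square}, the square $[-6n,2n]\times[-4n,4n]$ is crossed from left to right at level $\ell_0$ with probability at least $1/2$. Such a crossing contains a left-right crossing of the strip $[-n-y,n-y]\times\R$. This subpath starts in one of $16$ vertical intervals of length $n/2$, centered at integer heights $y_1,\dots,y_{16}\in[-4n,4n]$. If it starts in the $j$-th interval and avoids $(0,y_j)+B_m$, then the image of $\mathsf A_n(y,m)$ under the isometry $(x_1,x_2)\mapsto(x_2-y,x_1+y_j)$ occurs.

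By \eqref{avoid}, with probability at least $\frac12-\frac{16}{64}=\frac14$ some crossing of the square meets one of these $16$ boxes. The square lies in $\mathcal R_{4n}$ and has the same left side. So one of the events $\mathsf W_{4n}(y_j,m)$ has probability at least $1/64$ at level $\ell_0$.

\medskip
\textbf{Step 3: closing.} Let $n_1\ge16$ be a scale that is not good. Let $n_0\le n_1/4$ be the largest good scale below it, or $n_0=4$ if there is none. Put $m=4n_0\le n_1$.

With probability at least $c$, the annulus $B_{2m}\setminus B_m$ contains a circuit around $B_m$ at level $\ell_0-3\eps$. If $n_0$ is good, this follows from Step 1 and gluing. If $n_0=4$, it follows from Lemma \ref{dep} a) by shifting $G_0$.

The scale $4n_0$ reaches $m$ by Corollary \ref{square}. By Step 2 and induction, $4n_1$ reaches $m$, say with height $y$. Apply Corollary \ref{fkg} a) to $\mathsf W_{4n_1}(y,m)$, its mirror image, and the circuit translated by $(0,y)$. Both paths meet the circuit. We obtain a lengthwise crossing of a fixed $12n_1\times10n_1$ rectangle at level $\ell_0-4\eps$, with probability at least $c$.

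\medskip
\textbf{Conclusion.} Every scale $n_1\ge16$ is covered by Step 1 or by Step 3. By gluing, for every large $n$ the rectangle $[0,\alpha n]\times[0,n/2]$ is crossed lengthwise at level $\ell_0-5\eps$ with probability at least $c(\alpha)>0$. Apply Corollary \ref{fkg} b) with $S=\{0\}\times\{0,\dots,\lfloor n/2\rfloor\}$.
\end{proof}

\section{Renormalization}\label{s6}

Let $R_n=10^n$. For $x\in\Z^2$ and $u\in C(\R^2)$, define
\[
M_n^x(u)=\inf_\gamma\max_\gamma u,
\]
where $\gamma$ ranges over the paths in $x+B_{2R_n}$ from $x+B_{R_n}$ to the boundary. Write $M_n=M_n^0$. By Proposition \ref{rsw}, the annulus contains a circuit at any level $\ell<\delta$ with high probability. Hence
\begin{equation}\label{start}
\Pro[M_n(F)<\ell]\longrightarrow0\qquad\text{for every }\ell<\delta .
\end{equation}
Let $\mathcal G_n(\ell)$ be the event that $M_n^x(F)\ge\ell$ for all $x\in R_n\Z^2\cap B_{30R_n}$.

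\begin{proposition}\label{renorm}
Let $\ell<\delta$.
\begin{itemize}
\item[a)] Almost surely, $\mathcal G_n(\ell)$ holds for all large $n$.
\item[b)] If $\bar\kappa(r)=O(r^{-\beta})$ for some $\beta>0$, then $\Pro[\mathcal G_n(\ell)^c]\le C\exp(-R_n^c)$.
\end{itemize}
\end{proposition}

We need a decoupling estimate. Its Gaussian part is the covariance bound for thresholds used by Muirhead \cite{Mui}.

\begin{lemma}\label{dec}
Let $\Phi_1,\Phi_2$ be admissible, with compact sets $D_1,D_2$ at distance at least $r\ge1$. Then $\Cov(\Phi_1(F),\Phi_2(F))\le C(\bar\kappa(r)+1/r)$.
\end{lemma}
\begin{proof}
Approximate as in Proposition \ref{var}. By the Gaussian covariance formula and Lemma \ref{dep} b), the covariance given $\sigma$ is at most $C\bar\kappa(r)+Cr^{-3}$. By Lemma \ref{dep} d), $\E[\Phi_j(F)\mid\sigma]$ is within $C/r$ of a function of the signs based within distance $r/3$ of $D_j$. These two functions are independent.
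\end{proof}

\begin{proof}[Proof of Proposition \ref{renorm} a)]
Realize $g_0$ as a sum of independent fields, one for each band $1/R_{n+1}<\lambda\le1/R_n$. Let $g_n$ be its part with frequencies $\lambda\le1/R_n$, and set
\[
F_n(x)=(f-g_n)(x,t\chi(x)),\qquad s_n=\frac1{R_n}+\int\min\Big\{\lambda R_n,\frac1{\lambda R_n}\Big\}\,\m(d\lambda).
\]
Then $\sum_ns_n<\infty$, since $\m$ is finite. By \eqref{spec}, the covariance of $f-g_n$ is at most $s_n$ in absolute value at distances larger than $R_n$. The proof of Lemma \ref{dec} applies to the $\Z^2$-stationary field $F_n$, and at such distances it gives the bound $Cs_n$.

Let $\|\cdot\|_n$ be the supremum norm on $B_{40R_n}\times[-1,1]$. We have $\Var(g_n(0)-g_{n+1}(0))\le10s_n$, and each spatial derivative of $g_n$ of order $j\ge1$ has variance at most $R_n^{-2j}s_n$. The Sobolev inequality at scale $R_n$ therefore gives
\begin{equation}\label{low}
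\E\|g_n-g_{n+1}\|_n^2\le Cs_n,\qquad\E\|g_n-g_n(0)\|_n^2\le Cs_n .
\end{equation}
Moreover $g_n(0)\to0$ a.s., as the tail of a convergent series of independent variables. Hence $\|g_n\|_n\to0$ a.s.

Fix $\ell'\in(\ell,\delta)$ and define
\[
Y_n^x=\min\{1,(\ell'-M_n^x(F_n))_+\},\qquad a_n=\E(Y_n^0)^2,\qquad p_n=\Pro[Y_n^0>0].
\]
By \eqref{start} and $\|g_n\|_n\to0$, we have $p_n\to0$.

A path from $B_{R_{n+1}}$ to $\partial B_{2R_{n+1}}$ crosses two annuli of scale $R_n$, centered at points $x\in R_n\Z^2\cap\partial B_{10R_n}$ and $y\in R_n\Z^2\cap\partial B_{20R_n}$. There are boundedly many such pairs, and the two annuli are at distance at least $6R_n$. Therefore
\[
Y_{n+1}^0\le\max_{x,y}\min\{Y_n^x,Y_n^y\}+\|g_n-g_{n+1}\|_n .
\]
Square this and use $\min\{Y,Y'\}^2\le YY'$. The decoupling bound (applied to $1-Y_n^x$ and $1-Y_n^y$), \eqref{low} and the Cauchy--Schwarz inequality give
\begin{equation}\label{rec}
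a_{n+1}\le C(\E Y_n^0)^2+Cs_n\le Cp_na_n+Cs_n .
\end{equation}
Since $p_n\to0$, it follows that $\sum_na_n<\infty$. By stationarity, $\max\{Y_n^x:x\in R_n\Z^2\cap B_{30R_n}\}$ tends to $0$ a.s. As $\|g_n\|_n\to0$ and $\ell<\ell'$, this proves a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{renorm} b)]
We may assume that $\beta\le1$. Define $Y_n^x$ and $a_n$ as above, but with $F$ in place of $F_n$. By Lemma \ref{dec}, \eqref{rec} holds with $R_n^{-\beta}$ in place of $s_n$. So $a_n\le CR_n^{-\beta}$.

Let $R=R_j$ be large. Choose $r=R_n$ such that $J:=R/r$ satisfies $J\le R^{\beta/4}<10J$. Then $J^2r^{-\beta}\le1$. Let
\[
T=\Big(\sum_{x\in r\Z^2\cap B_{2R}}(Y_n^x)^2\Big)^{1/2}.
\]
If $M_j(F)<\ell$, then a path in $\{F<\ell\}$ crosses at least $cJ$ annuli of scale $r$, so $T^2\ge c_1J$ for some $c_1>0$.

Given $\sigma$, the variable $T$ is a $C$-Lipschitz function of $G$. Indeed, pick any points $z_x\in x+B_{2r}$. By Lemma \ref{dep} b), the Gram matrix of the vectors $\nabla F(z_x)$ has absolute row sums at most $C+CJ^2\kk(r)\le C$. So changing $G$ by $b$ changes the vector $(F(z_x))_x$ by at most $C|b|$ in Euclidean norm. Taking for $z_x$ the point where the change of $F$ is largest proves the claim. Consequently $\Pro[T\ge\E[T\mid\sigma]+u]\le e^{-cu^2}$.

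Let $U_x\in[0,1]$ be the conditional expectation of $(Y_n^x)^2$ given the signs based in $x+B_{3r}$. By Lemma \ref{dep} d),
\[
\E[T\mid\sigma]^2\le\sum_xU_x+CJ^2/r\le\sum_xU_x+C .
\]
The $U_x$ split into $49$ families of independent variables, and $\sum_x\E U_x\le CJ^2a_n\le C$. Since $\E e^{U_x}\le e^{2\E U_x}$, we get $\Pro[\sum_xU_x\ge u]\le Ce^{-u/49}$.

The two bounds give $\Pro[M_j(F)<\ell]\le\Pro[T^2\ge c_1J]\le Ce^{-cJ}$. A union bound over the boundedly many centers in $\mathcal G_j(\ell)$ concludes.
\end{proof}

\section{Unbounded components in thin slabs}\label{s7}

\begin{theorem}\label{planar}
For every $\ell<\delta$, the set $\{F>\ell\}$ a.s.\ has a unique unbounded component. If $\bar\kappa(r)=O(r^{-\beta})$ for some $\beta>0$, this component meets $B_R$ with probability at least $1-C\exp(-R^c)$.
\end{theorem}
\begin{proof}
Fix $\ell'\in(\ell,\delta)$. On $\mathcal G_n(\ell')$, no path in $\{F<\ell'\}\cap B_{30R_n}$ has endpoints at $\ell^\infty$-distance $3R_n$ or more. By duality, every rectangle in $B_{30R_n}$ with sides at least $3R_n$ is then crossed in both directions by $\{F>\ell\}$.

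Suppose that $\mathcal G_n(\ell')$ holds for all $n\ge n_0$. Take a horizontal crossing of $[0,3R_{n+1}]\times[0,3R_n]$ for even $n$, and a vertical crossing of $[0,3R_n]\times[0,3R_{n+1}]$ for odd $n$. Consecutive crossings intersect, so they form an unbounded connected set that meets $B_{30R_{n_0}}$. Moreover $\{F>\ell\}$ contains circuits around the origin at all large scales, which gives uniqueness. Both statements now follow from Proposition \ref{renorm}.
\end{proof}

\begin{proof}[Proof of Item i) of Theorem \ref{thm:main}]
Let $E=\R^2\times(-2t,2t)$. Lifting to the surface the component given by Theorem \ref{planar}, we see that $\{f>\delta/2\}\cap E$ a.s.\ has an unbounded component. This statement concerns only the law of $f$, so it also holds for $-f$.

Hence, for $|\ell|\le\delta/2$, there are unbounded components $\mathcal C^+$ of $\{f>\ell\}\cap E$ and $\mathcal C^-$ of $\{f<\ell\}\cap E$. Both meet the connected set $E\cap\{|x|>R\}$ for every $R$. By Lemma \ref{top}, $\{f=\ell\}\cap E$ has an unbounded component.

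Finally, undo the dilation and choose $t\le t_0$ proportional to $L$, so that a translate of $E$ fits in $\R^2\times[0,L]$. Then $\delta/2=\eta t/20\ge cL$.
\end{proof}

\section{A component that visits the whole space}\label{s8}

We return to general $d\ge3$ and write points as $(x,y)\in\R^2\times\R^{d-2}$. Let $\mathcal T(y,r)=\R^2\times\{y':|y'-y|<r\}$. The \emph{density} of an open subset $\mathcal C$ of such a tube is
\[
\liminf_{R\to\infty}R^{-2}\,\mathrm{Vol}\big(\mathcal C\cap(B_R\times\R^{d-2})\big).
\]
The next lemma combines a classical density argument with a Cameron--Martin shift, as used in \cite{Sev}.

\begin{lemma}\label{unique}
There exists $t_1>0$ such that, for every $\ell$, a.s.\ at most one component of $\{f>\ell\}\cap\mathcal T(0,t_1)$ has positive density.
\end{lemma}
\begin{proof}
We first find a Cameron--Martin function that is positive on a tube. Choose a shell $\lambda_1\le\lambda\le2\lambda_1$, $\lambda_1>0$, of positive spectral mass, and let $\m_1$ be the normalized radial measure on it. Let $\rho_1$ be a rescaling of $\rho$ with Fourier support in $\{|\xi|\le\lambda_1/2\}$. Define $h$ by its planar Fourier transform
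\[
\hat h(\xi,y)=\hat\rho_1(\xi)\hat w(\xi)\iint\cos(\omega\,\vartheta\cdot y)\,d\vartheta\,\m_1(d\lambda),
\]
where $d\vartheta$ is the uniform probability measure on the unit sphere of $\R^{d-2}$. The projection to $\R^2$ of the uniform measure on the sphere of radius $\lambda$ has density $c_d\lambda^{2-d}\omega^{d-4}$, which is bounded below on the support of $\hat\rho_1$. So $h$ belongs to the Cameron--Martin space. As in \eqref{kern}, $|h(x,y)-\rho_1\star w(x)|\le C|y|^2w(x)$ for $|y|\le1$. Hence $h\ge cw$ on $\mathcal T=\mathcal T(0,t_1)$ if $t_1$ is small.

Let $D_*$ be the supremum of the densities of the components of $\{f>\ell\}\cap\mathcal T$. It is invariant under translations of $\R^2$, and $\kappa\to0$ implies that these act ergodically. So $D_*$ is a.s.\ constant.

Suppose that, with positive probability, two components have positive density. On this event there are two distinct components whose densities add up to more than $D_*$. For some deterministic $R$ and $K$, with positive probability both meet $\mathcal T\cap\{|x|<R\}$ and $f+Kh>\ell$ on that set. Since $h\ge0$ on $\mathcal T$, the set $\{f+Kh>\ell\}\cap\mathcal T$ then has a component of density larger than $D_*$. This contradicts the absolute continuity of the law of $f+Kh$ with respect to that of $f$.
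\end{proof}

\begin{proof}[Proof of Item ii) of Theorem \ref{thm:main}]
The restriction of $f$ to $\R^{d'}$ satisfies the same assumptions, so it suffices to treat $d'=d$. Take $t\le\min\{t_0,t_1/3\}$ and $\ell_*=\delta/2$. Construct $f$ on $\R^3$ as in Section \ref{s3}, and extend it to $\R^d$ using its conditional law given its values on $\R^3$.

Consider the component of $\{f>\ell_*\}\cap\mathcal T(0,2t)$ that contains the lift of the unbounded component of $\{F>\ell_*\}$. It is a non-empty open random set that is $\Z^2$-stationary. By the ergodic theorem it a.s.\ has positive density.

Let $\mathcal D_y$ be the union of the components of positive density of $\{f>\ell_*\}\cap\mathcal T(y,2t)$. By the above, Theorem \ref{planar} and the stationarity of $f$, each $\mathcal D_y$ is a.s.\ non-empty, and
\begin{equation}\label{ubi}
\Pro\big[\dist((x,y),\mathcal D_y)>R\big]\le C\exp(-R^c)\qquad\text{for all }(x,y).
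\end{equation}
If $y,y'$ are neighbours in $t\Z^{d-2}$, then $\mathcal D_y$ and $\mathcal D_{y'}$ both lie in $\mathcal T(y,t_1)$. By Lemma \ref{unique}, they lie in the same component of $\{f>\ell_*\}$. So a single component $\mathcal C^+$ of $\{f>\ell_*\}$ contains all the $\mathcal D_y$ with $y\in t\Z^{d-2}$.

Apply the Borel--Cantelli lemma to \eqref{ubi} over $(x,y)\in\Z^2\times t\Z^{d-2}$, with radius $(\log(2+|(x,y)|))^{2/c}$. For $N>2/c$, it shows that a.s.\ $\mathcal C^+$ meets every ball of radius $(\log R)^N$ in $[-R,R]^d$, for all large $R$. By symmetry, the same holds for a component $\mathcal C^-$ of $\{f<-\ell_*\}$. For $|\ell|\le\ell_*$, apply Lemma \ref{top} with $E=\R^d$ to the components of $\{f>\ell\}$ and $\{f<\ell\}$ that contain $\mathcal C^+$ and $\mathcal C^-$.
\end{proof}

\appendix
\section{From excursion sets to level sets}

\begin{lemma}\label{top}
Let $E\subset\R^d$ be open and convex, and let $u:E\to\R$ be continuous. Let $\mathcal C^+$ and $\mathcal C^-$ be components of $\{u>\ell\}$ and $\{u<\ell\}$. Then some connected subset of $\{u=\ell\}$ meets every connected subset of $E$ that meets both $\mathcal C^+$ and $\mathcal C^-$.
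\end{lemma}
\begin{proof}
Closures and boundaries are relative to $E$. Let $U$ be the component of $E\setminus\overline{\mathcal C^+}$ that contains $\mathcal C^-$. The set $E\setminus U$ is connected, because every other component has a boundary point in $\overline{\mathcal C^+}$. The space $E$ is homeomorphic to $\R^d$, hence unicoherent: two closed connected sets that cover it have a connected intersection. So $\partial U=\overline U\cap(E\setminus U)$ is connected. It is contained in $\partial\mathcal C^+\subset\{u=\ell\}$, and it separates $\mathcal C^+$ from $\mathcal C^-$.
\end{proof}

\end{document}
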